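\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RR}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Fixed points of the projection body operator and an extension of Weil's theorem to arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a convex body in $\R^d$, $d\geq3$, is homothetic to its second projection body, then either it is a direct sum of lower dimensional bodies with the same property, or its boundary is real analytic and has positive curvature. No regularity and no closeness to the ball is assumed. This extends Weil's 1971 theorem on polytopes and describes the limit points of the iterated projection bodies of an arbitrary convex body. In $\R^3$, the non-analytic solutions are precisely the centrally symmetric cylinders. Whether the analytic solutions must be ellipsoids remains open.
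\end{abstract}

\section{Introduction}

We work in $\R^d$ with the inner product $\ip xy$, the Euclidean norm $|x|$, the unit ball $B_2^d$ and the unit sphere $\Sp^{d-1}$. A {\em convex body} is a compact convex set with interior points. Its volume is $|K|$, its {\em support function} is $h_K(u)=\max_{x\in K}\ip xu$, and its surface area measure is $S_K$. The {\em Banach-Mazur distance} of two origin-symmetric convex bodies $K,L$ is the least $t\geq1$ such that $L\subset TK\subset tL$ for some $T\in GL(d)$. We call $K$ the {\em direct sum} of $K_1,\dots,K_m$ if $K=K_1+\dots+K_m$, where $K_i$ is a convex body in a subspace $E_i\neq\{0\}$ and $\R^d=E_1\oplus\dots\oplus E_m$. If this is possible only for $m=1$, then $K$ is {\em indecomposable}. A {\em cylinder} in $\R^3$ is a direct sum of a segment and a planar convex body. Our general references are \cite{Ga,Gr,Sc2}.

The projection body $\Pi K$ of a convex body $K$ is given by
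$$h_{\Pi K}(x)=|K|x^\perp|=\frac12\int_{\Sp^{d-1}}|\ip xu|\,dS_K(u),\qquad x\in\Sp^{d-1},$$
where $K|x^\perp$ is the orthogonal projection of $K$ onto $x^\perp$. For $d=1$ we set $\Pi K=[-1,1]$. Let us call $K$ a {\em fixed point} if $\Pi^2K$ is homothetic to $K$. This property is affine invariant. Segments, centrally symmetric planar bodies, ellipsoids and direct sums of these are fixed points, and it is a long-standing problem to find all of them (see \cite[Chapter 4]{Ga}). For polytopes, the answer was given by Weil \cite{W1}.

\begin{oldtheorem}\label{weil}
A polytope is a fixed point if and only if it is a direct sum of segments and centrally symmetric polygons.
\end{oldtheorem}

Later work has concentrated on a neighborhood of the ball. Following the treatment of intersection bodies by Fish, Nazarov, Ryabogin and Zvavitch \cite{FNRZ}, Saroglou and Zvavitch \cite{SZ} proved that $\Pi^mK\to B_2^d$ in the Banach-Mazur distance if $d\geq3$ and $S_K$ has a density which is uniformly close to $1$. They suggested that absolute continuity of $S_K$ might be enough. Further local uniqueness theorems are due to Ivaki \cite{Iv} and to Ortega-Moreno and Schuster \cite{OS}, and it is conjectured that for $d\geq 3$ the smooth fixed points are ellipsoids (see \cite{BO}). For intersection bodies, the global problem was solved by Milman, Shabelman and Yehudayoff \cite{MSY} by means of Steiner symmetrization, a tool which is known to fail for the volume of projection bodies \cite{Sa}.

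These results leave out almost all non-smooth bodies. A fixed point could, a priori, have infinitely many facets, or both facets and curved parts, or a singular continuous surface area measure. Since $\Pi$ maps polytopes to polytopes, one cannot simply argue that it improves regularity. Our main result says that, in dimension at least three, direct sums are the only source of singularities.

\begin{theorem}\label{main}
A convex body is a fixed point if and only if it is a direct sum of one or more bodies, each of which is
\begin{itemize}
\item[(i)] a segment, or
\item[(ii)] a centrally symmetric planar convex body, or
\item[(iii)] a fixed point of dimension at least $3$ whose boundary is real analytic and has everywhere positive Gauss curvature.
\end{itemize}
\end{theorem}

Thus, for $d\geq3$, a single boundary point at which analyticity or positivity of the curvature fails forces a fixed point to split. In particular, a fixed point which is strictly convex or of class $C^1$ is of type (iii), and in $\R^3$ the fixed points which are not of type (iii) are exactly the centrally symmetric cylinders. Theorem \ref{weil} is a special case and is not used in the proof.

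Fixed points are tied to Petty's affine invariant $P(K)=|\Pi K|/|K|^{d-1}$ by Schneider's inequality \cite{Sc1}
\begin{equation}\label{schneider}
P(\Pi K)\leq P(K),
\end{equation}
in which equality holds exactly for fixed points. It follows that Theorem \ref{main} covers all periodic points as well: if $\Pi^kK$ is an affine image of $K$ for some $k\geq1$, then $K$ is a fixed point. Petty's conjecture that ellipsoids minimize $P$ is proved in recent preprints of Chen, Feng, Li, Xi and Xu \cite{CFLXX} for $d=3$ and of OpenAI \cite{OAI} for $d\geq4$. This identifies the fixed points with the smallest value of $P$, but not the others, and we do not use it. It is the set of all fixed points that governs the iterations.

\begin{theorem}\label{iterates}
For every convex body $K$ in $\R^d$, each Banach-Mazur limit point of the sequence $\{\Pi^mK\}$ is a direct sum of bodies of types (i)--(iii). If $d=3$ and $\Pi K$ is not a cylinder, then every limit point is of type (iii).
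\end{theorem}

\begin{proof}
By (\ref{schneider}), the sequence $P(\Pi^mK)$ converges. Since $P$ and $\Pi$ are continuous, any limit point $L$ satisfies $P(L)=P(\Pi L)$, and Theorem \ref{main} applies to $L$. Suppose that $d=3$ and that $L$ is a cylinder, so that $P(L)=8$. Saroglou \cite{Sa} proved that $P\leq8$ for all three-dimensional projection bodies. Hence $8\geq P(\Pi K)\geq P(\Pi^2K)\geq8$, and $\Pi K$ is a fixed point. Then $\Pi K$ is a linear image of $L$ or of $\Pi L$, and both are cylinders.
\end{proof}

\begin{remark}
We do not prove that the bodies of type (iii) are ellipsoids. By Theorem \ref{main}, this is all that is missing from a complete classification. By Theorem \ref{iterates}, in $\R^3$ it is equivalent to the convergence suggested in \cite{SZ}, and it would give $\Pi^mK\to B_2^3$ whenever $\Pi K$ is not a cylinder.
\end{remark}

The proof of Theorem \ref{main} treats the equation as a question of incidence geometry. A fixed point gives a measure on the points of the real projective space and a measure on its hyperplanes, which reproduce each other under joins and intersections. In Section 2 we show that, in the indecomposable case, these measures vanish on proper subspaces. In Section 3 we prove an almost optimal bound for their concentration near subspaces, using an argument of Szemer\'edi--Trotter type and Bourgain's projection theorem. Section 4 completes the proof by means of spherical harmonics.

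\section{Fixed points and proper subspaces}

We begin with some notation. Assume that $d\geq3$. We write $[v_1,\dots,v_k]$ for the $k$-dimensional volume of the parallelepiped spanned by $v_1,\dots,v_k$, and $\hat v=v/|v|$. The vector $y=v_1\wedge\dots\wedge v_{d-1}$ is defined by $\ip yz=\det(v_1,\dots,v_{d-1},z)$. Finite families of vectors may appear in place of vectors in these expressions. Measures on $\Sp^{d-1}$ are finite and even, $\|\lambda\|$ is the total mass of $\lambda$, and the measure of a subset of $\R^d$ means the measure of its intersection with the sphere.

For a measure $\mu$, define the measure $\Q\mu$ by
\begin{equation}\label{defQ}
\int\varphi\,d\Q\mu=\frac1{(d-1)!}\int\varphi(\hat y)\,|y|\,d\mu(x_1)\dots d\mu(x_{d-1}),\qquad y=x_1\wedge\dots\wedge x_{d-1},
\end{equation}
for even functions $\varphi$. If $h_K(u)=\frac12\int|\ip xu|\,d\mu(x)$, then $\mu$ is uniquely determined by $K$, and $S_K=2\Q\mu$ (see \cite{W2} or \cite[Section 5.3]{Sc2}). A fixed point $K$ has such a representation after a translation, and $\Q^2\mu$ is a multiple of $\mu$. Since $\Q^2$ is homogeneous of degree $(d-1)^2>1$, we can dilate $K$ so that
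\begin{equation}\label{system}
\nu=\Q\mu,\qquad\mu=\Q\nu .
\end{equation}

In Sections 2 and 3, $K$ is an {\em indecomposable} fixed point and $\mu,\nu$ are as in (\ref{system}). Neither measure is concentrated on a hyperplane. Moreover,
\begin{equation}\label{irred}
\text{neither $\mu$ nor $\nu$ is concentrated on the union of two complementary proper subspaces.}
\end{equation}
For $\mu$ this follows from indecomposability. If $\nu$ were concentrated on such a union $E\cup E'$, then $\mu=\Q\nu$ would be concentrated on $E^\perp\cup E'^\perp$. Our assumptions are therefore symmetric in $\mu$ and $\nu$, and we shall interchange the two freely.

\begin{lemma}\label{dichotomy}
Either both $\mu$ and $\nu$ are purely atomic, or both vanish on all proper subspaces.
\end{lemma}

\begin{proof}
Call a nonzero measure {\em generic} on a subspace $E$ if it is concentrated on $E$ and vanishes on every proper subspace of $E$. By removing first the lines of positive measure, then the planes, and so on, we can write any measure as a countable sum $\lambda=\sum_{E\in\mathcal E(\lambda)}\lambda_E$, with $\lambda_E$ generic on $E$. This decomposition is unique, because generic measures on different subspaces are mutually singular. Hence
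$$c(\lambda)=\sum_{E\in\mathcal E(\lambda)}\|\lambda_E\|\dim E$$
is countably additive in $\lambda$. Note also that if $\lambda_i$ is generic on $E_i$, then a multilinear function which is not identically zero on $\prod E_i$ is nonzero $\prod\lambda_i$-almost everywhere. This follows by induction from Fubini's theorem.

Consider the measure
$$d\beta=\frac1{(d-1)!}|\det(x_1,\dots,x_d)|\,d\mu(x_1)\dots d\mu(x_d)$$
on bases, and let $y_1,\dots,y_d$ be the dual basis of $x_1,\dots,x_d$. By (\ref{defQ}), the images of $\beta$ under the maps $x_i$ and $\hat y_j$ are, respectively,
$$dp(x)=\Big(\int|\ip xu|\,d\nu(u)\Big)d\mu(x),\qquad dq(u)=\Big(\int|\ip xu|\,d\mu(x)\Big)d\nu(u).$$
The decomposition of $\mu$ splits $\beta$ into parts $\beta_{\bf E}$, where ${\bf E}=(E_1,\dots,E_d)\in\mathcal E(\mu)^d$, and $\beta_{\bf E}\neq0$ exactly when $\prod E_i$ contains a basis. For such ${\bf E}$, let $G_j$ be the span of all vectors $\bigwedge_{i\neq j}x_i$ with $x_i\in E_i$. By the remark on multilinear functions, the image of $\beta_{\bf E}$ under $\hat y_j$ is generic on $G_j$. Its image under $x_i$ is generic on $E_i$. Thus
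\begin{equation}\label{dimcount}
d\,\big(c(q)-c(p)\big)=\sum_{\bf E}\|\beta_{\bf E}\|\Big(\sum_j\dim G_j-\sum_i\dim E_i\Big).
\end{equation}

Regard $\mathcal M=\prod E_i$ and $\mathcal M'=\prod G_j$ as spaces of matrices, listed by columns. The map $X\mapsto(X^{-1})^t$ takes the invertible elements of $\mathcal M$ into $\mathcal M'$. Differentiating at such an element $X$, we get
\begin{equation}\label{tangent}
X^{-1}\mathcal MX^{-1}\subset(\mathcal M')^t .
\end{equation}
So all terms in (\ref{dimcount}) are nonnegative and $c(p)\leq c(q)$. Interchanging $\mu$ and $\nu$ interchanges $p$ and $q$. Hence $c(p)=c(q)$, and equality always holds in (\ref{tangent}). The right-hand side of (\ref{tangent}) is invariant under left multiplication by diagonal matrices. Therefore each $X^{-1}E_i$ is invariant under diagonal matrices, that is, it is a coordinate subspace. We have proved:
\begin{equation}\label{star}
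\text{if $x_i\in E_i\in\mathcal E(\mu)$ and $x_1,\dots,x_d$ is a basis, then each $E_i$ is spanned by some of the $x_j$.}
\end{equation}

Suppose that $E\in\mathcal E(\mu)$ has dimension $k$, with $2\leq k\leq d-1$. Let $Y$ be the union of the members of $\mathcal E(\mu)$. Choose $x_{k+1},\dots,x_d\in Y$ spanning a complement $E'$ of $E$. By (\ref{irred}), there is $x_k=a+a'\in Y$ with $a\in E\setminus\{0\}$ and $a'\in E'\setminus\{0\}$. Complete $a$ to a basis $x_1,\dots,x_{k-1},a$ of $E$. Then $x_1,\dots,x_d$ is a basis of $\R^d$ with $x_1\in E$ and with only $k-1$ members in $E$. This contradicts (\ref{star}).

So $\mathcal E(\mu)$ can only contain lines and $\R^d$, and the same holds for $\mathcal E(\nu)$. If $\mathcal E(\mu)$ contained both a line $E$ and $\R^d$, then the choice ${\bf E}=(E,\R^d,\dots,\R^d)$ would give $G_d=E^\perp\in\mathcal E(q)=\mathcal E(\nu)$, which is impossible as $d\geq3$. Thus $\mu$ is purely atomic or vanishes on proper subspaces. Each of these properties passes to $\Q\mu$.
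\end{proof}

Our next aim is to rule out the first alternative. Suppose that it holds. For each pair of opposite atoms of $\mu$, choose a vector on their line whose length is the mass of the pair. Let $\X$ be the set of these vectors, and define $\U$ in the same way from $\nu$. Then $\sum_{\X}|x|$ and $\sum_{\U}|u|$ are finite. Every hyperplane spanned by elements of $\X$ has the form $u^\perp$ with $u\in\U$, and
\begin{equation}\label{atomic}
|u|=\sum_{S\subset\X\cap u^\perp,\ \#S=d-1}[S],\qquad u\in\U .
\end{equation}
The same is true with $\X$ and $\U$ interchanged. The following is the classical construction of a M\"obius net.

\begin{lemma}\label{net}
The plane spanned by two distinct elements of $\X$ contains infinitely many elements of $\X$, and similarly for $\U$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the family of subspaces spanned by subsets of $\X$. The dual of a basis in $\X$ is, up to scalars, a basis in $\U$, and conversely. So $V\in\mathcal L$ if and only if $V^\perp$ is spanned by a subset of $\U$. It follows that $\mathcal L$ is closed under intersections as well as sums.

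Complete the given elements $e_1,e_2$ to a basis $e_1,\dots,e_d$ in $\X$. Join $i$ and $j$ if some $x=\sum t_ke_k\in\X$ has $t_it_j\neq0$. In this case $t_ie_i+t_je_j$ spans a line of $\mathcal L$, namely the intersection of $\lin(e_i,e_j)$ with the span of $x$ and the remaining $e_k$. By (\ref{irred}) the graph is connected. Rescale the $e_i$ so that $\R(e_i-e_j)\in\mathcal L$ for the edges of a spanning tree. This then holds for all $i\neq j$, because $\lin(e_i-e_j,e_j-e_k)\cap\lin(e_i,e_k)=\R(e_i-e_k)$. Finally,
\begin{align*}
\lin(e_1-ke_2,\,e_3)\cap\lin(e_1-e_3,\,e_2)&=\R(e_1-ke_2-e_3),\\
\lin(e_1-ke_2-e_3,\,e_3-e_2)\cap\lin(e_1,e_2)&=\R(e_1-(k+1)e_2),
\end{align*}
so $\R(e_1-ke_2)\in\mathcal L$ for all integers $k\geq1$.
\end{proof}

This excludes polytopes. It does not exclude, say, atoms in all rational directions, and for that we have to use the weights in (\ref{atomic}). The passage to an amenable cover in the last step below is an idea that goes back to Kesten \cite{Ke}.

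\begin{lemma}\label{diffuse}
The measures $\mu$ and $\nu$ vanish on all proper subspaces.
\end{lemma}

\begin{proof}
Otherwise they are purely atomic. In this proof, $F$ and $G$ denote linearly independent $(d-2)$-element subsets of $\X$ and $\U$, respectively. Set $\Delta(F,G)=|\det(\ip fg)_{f\in F,\,g\in G}|$. For $z\in G^\perp$ we have
\begin{equation}\label{cb}
G\wedge(F\wedge z)=\pm\Delta(F,G)z .
\end{equation}
Indeed, the inner product of the left-hand side with a vector $w$ is $\pm\ip{G\wedge w}{F\wedge z}$, which equals $\pm\Delta(F,G)\ip wz$ by the Cauchy--Binet formula. Thus, when $\Delta=\Delta(F,G)\neq0$, the linear maps
$$T_{FG}:G^\perp\to F^\perp,\quad z\mapsto\Delta^{-1/2}F\wedge z,\qquad\qquad T_{GF}:F^\perp\to G^\perp,\quad v\mapsto\Delta^{-1/2}G\wedge v$$
are inverse to each other up to sign.

\medskip
\noindent{\em Step 1: a linear inequality.} For nonzero $v\in F^\perp$ and $z\in G^\perp$, put
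$$m_F(v)=\frac1{|v|}\sum_{x\in\X\cap v^\perp}[F,x],\qquad m_G(z)=\frac1{|z|}\sum_{u\in\U\cap z^\perp}[G,u].$$
The plane $F^\perp$ is spanned by elements of $\U$, and $m_F(u)>0$ for $u\in\U\cap F^\perp$ by (\ref{atomic}). So, by Lemma \ref{net}, each function $m_F$ is positive in infinitely many directions. The same holds for $m_G$.

Fix $G$ and a finite family $\mathcal F$ of sets $F$ with $\Delta(F,G)\neq0$. We claim that, for all $z\in G^\perp$ outside finitely many lines,
\begin{equation}\label{super}
m_G(z)\geq\sum_{F\in\mathcal F}\Delta(F,G)^{1/2}\,m_F(T_{FG}z).
\end{equation}
By (\ref{atomic}), $m_G(z)$ is the sum of the numbers $[G,\bigwedge S]/|z|$ over all $(d-1)$-element sets $S\subset\X$ with $\bigwedge S\perp z$. Let $F\in\mathcal F$, $v=T_{FG}z$ and $x\in(\X\cap v^\perp)\setminus\lin F$. Then $F\wedge x=\pm[F,x]\hat v$ and $v\perp z$. So $S=F\cup\{x\}$ occurs in the sum, and by (\ref{cb}) it contributes $\Delta(F,G)^{1/2}[F,x]/|v|$. Each pair $(F,x)$ arises in this way for only one direction of $z$. After excluding finitely many directions, we may therefore assume that $x$ never belongs to the finite set $\bigcup\mathcal F$. Then $S$ determines $(F,x)$, and (\ref{super}) follows. The analogous inequality holds for $m_F$.

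\medskip
\noindent{\em Step 2: a graph of norm greater than one.} Let $\mathcal V$ be the set of pairs $(F,u)$ with $u\in\U\cap F^\perp$, and $\mathcal V'$ the set of pairs $(G,x)$ with $x\in\X\cap G^\perp$. Form a bipartite graph by joining $(F,u)$ and $(G,x)$, with weight $\Delta(F,G)^{1/2}$, whenever $x\perp u$ and $\Delta(F,G)\neq0$. We show that its weighted adjacency operator on $\ell^2$ has norm greater than $1$.

Let $\mathcal I=\{(x,u)\in\X\times\U:x\perp u\}$. Define $B:\ell^2(\mathcal I)\to\ell^2(\mathcal V)$ and $B':\ell^2(\mathcal I)\to\ell^2(\mathcal V')$ by
$$B\phi(F,u)=\sum_{x\in\X\cap u^\perp}\Big(\frac{[F,x]}{|u|}\Big)^{1/2}\phi(x,u),\qquad
B'\phi(G,x)=\sum_{u\in\U\cap x^\perp}\Big(\frac{[G,u]}{|x|}\Big)^{1/2}\phi(x,u).$$
The operator $B$ is a direct sum of blocks indexed by $u$, each of Hilbert--Schmidt norm $\sqrt{d-1}$ by (\ref{atomic}). So $B$ is bounded, and so is $B'$. If $(F,u)\in\mathcal V$, $(G,x)\in\mathcal V'$ and $x\perp u$, then $F\wedge x=\pm[F,x]\hat u$, and (\ref{cb}) gives $\Delta(F,G)=[F,x][G,u]/(|x||u|)$. Hence the matrix of weights is $B'B^*$.

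Choose a $d\times d$ matrix $A$ such that $\ip{Ax}u\neq0$ on the countable set $\mathcal I$, and let $\phi(x,u)=|\ip{Ax}u|^{1/2}$. Then $\phi\in\ell^2(\mathcal I)$. Given $(x,u)\in\mathcal I$ and a basis $S\subset\X$ of $u^\perp$, write $x=\sum_{x'\in S}t_{S,x'}x'$. Since $[S\setminus\{x'\},x]=|t_{S,x'}|[S]$, the subadditivity of the square root and (\ref{atomic}) yield
$$B^*B\phi(x,u)=\sum_S\frac{[S]}{|u|}\sum_{x'\in S}|t_{S,x'}\ip{Ax'}u|^{1/2}\geq\sum_S\frac{[S]}{|u|}\,|\ip{Ax}u|^{1/2}=\phi(x,u).$$
The inequality is strict if $x$ has two nonzero coordinates in some basis $S$, and Lemma \ref{net} provides such a pair $(x,u)$. In the same way, $B'^*B'\phi\geq\phi$. All matrices here are nonnegative, so
$$(B'B^*)B\phi\geq B'\phi,\qquad(BB'^*)B'\phi\geq B\phi .$$
The first of these is not an identity, because $B'$ has no zero column. Taking norms, we conclude that $\|B'B^*\|>1$.

\medskip
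\noindent{\em Step 3: conclusion.} Denote the weights by $a_{bb'}$. By Step 2, there are a finite set $\mathcal W$ of vertices and a function $\psi\geq0$ on $\mathcal W$ such that
\begin{equation}\label{rayleigh}
\sum_{b,b'\in\mathcal W}a_{bb'}\psi(b)\psi(b')>\sum_{b\in\mathcal W}\psi(b)^2 .
\end{equation}
Each vertex $b$ carries a plane with a marked line, namely $F^\perp\supset\R u$ or $G^\perp\supset\R x$, and a function $m_b$ on this plane, namely $m_F$ or $m_G$. Each edge from $b$ to $b'$ carries a map $T_{b'b}$, namely $T_{FG}$ or $T_{GF}$, which takes one marked line to the other. Identify all these planes with $\R^2$, so that the marked lines become the first axis. Then the maps $T_{b'b}=T_{bb'}^{-1}$ belong to the group of invertible upper triangular matrices modulo $\pm1$.

This group is solvable, hence amenable as a discrete group. By F\o lner's criterion \cite{Fo}, for every $\eps>0$ it has a finite nonempty subset $\Phi$ such that $\#\{g\in\Phi:T_{b'b}g\in\Phi\}\geq(1-\eps)\#\Phi$ for all edges in $\mathcal W$. Let $\mathcal A$ be the symmetric matrix, indexed by $\mathcal W\times\Phi$, with entries $a_{bb'}$ in the positions $((b,g),(b',T_{b'b}g))$ and zeros elsewhere. For small $\eps$, (\ref{rayleigh}) shows that the function $(b,g)\mapsto\psi(b)$ has Rayleigh quotient greater than $1$. So $\mathcal A$ has a nonnegative eigenvector $\chi$ with eigenvalue $\lambda>1$.

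For $v\in\R^2\setminus\{0\}$, put $M_v(b,g)=m_b(gv)$. Distinct neighbors $(F,u)$ of a vertex $(G,x)$ have distinct sets $F$, as $u$ is parallel to $F\wedge x$, and similarly on the other side. Hence Step 1 gives $\mathcal AM_v\leq M_v$ for all $v$ outside finitely many lines. For these $v$,
$$\lambda\ip\chi{M_v}=\ip\chi{\mathcal AM_v}\leq\ip\chi{M_v},$$
so $\ip\chi{M_v}=0$. If $\chi(b,g)>0$, it follows that $m_b$ vanishes outside finitely many lines. This contradicts the first observation of Step 1.
\end{proof}

\section{Concentration near subspaces}

For $r>0$, set
$$\omega(r)=\max_{\lambda\in\{\mu,\nu\}}\ \sup_{w\in\Sp^{d-1}}\lambda\{x:|\ip xw|\leq r\}.$$
By Lemma \ref{diffuse} and compactness, $\omega(r)\to0$ as $r\to0$. In this section we improve this to $\omega(r)=O(r^\alpha)$ for every $\alpha<1$. Constants may depend on $d,\mu,\nu$, and the letter $C$ may change its value from line to line. We put $C_0=2d^{3/2}$.

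\begin{lemma}\label{pivot}
Let $1\leq k\leq d-1$, let $z_1,\dots,z_k$ be orthonormal and let $r>0$. Then
$$\nu\Big\{u:\max_{a}|\ip{z_a}u|\leq r\Big\}\leq\int\mu\{x:\dist(x,\lin(z_1,\dots,z_k,F))\leq C_0r\}^k\,d\mu^{d-1-k}(F).$$
In particular, the $r$-neighborhood of a subspace of codimension $k$ has $\mu$-measure and $\nu$-measure at most $C\omega(C_0r)^k$.
\end{lemma}

\begin{proof}
If $\sqrt d\,r>1/2$, the right-hand side is $\|\mu\|^{d-1}\geq\|\nu\|$. Assume that $\sqrt d\,r\leq1/2$. Let $x_1,\dots,x_{d-1}$ be independent unit vectors whose unit normal $u$ satisfies $|\ip{z_a}u|\leq r$ for all $a$. For $z\in\lin(z_1,\dots,z_k)$, the projection $z'$ of $z$ onto $u^\perp$ satisfies $|z-z'|\leq\sqrt d\,r|z|\leq|z|/2$.

Among the sets $J$ of $d-1-k$ indices, choose one which maximizes $[z_1',\dots,z_k',(x_j)_{j\in J}]$. These vectors form a basis of $u^\perp$. For $i\notin J$, write $x_i=z'+\sum_{j\in J}t_jx_j$ with $z\in\lin(z_1,\dots,z_k)$. By maximality and Cramer's rule, $|t_j|\leq1$. So $|z'|\leq d$, $|z|\leq2d$ and $|z-z'|\leq C_0r$. Thus each of the $k$ vectors $x_i$, $i\notin J$, lies within $C_0r$ of $\lin(z_1,\dots,z_k,(x_j)_{j\in J})$. It remains to use (\ref{defQ}) with $|y|\leq1$ and to sum over the at most $(d-1)!$ choices of $J$.
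\end{proof}

We now reduce the problem to the plane. For a measure $\sigma$ on $\R^2$, $\theta\in\Sp^1$ and $\delta>0$, let
$$I_\sigma(\theta,\delta)=(\sigma\times\sigma)\{(a,a'):|\ip{a-a'}\theta|\leq\delta\}.$$

\begin{lemma}\label{reduction}
For every $M>0$ there is a constant $C_1$ with the following property. Let $r>0$, $0<\alpha\leq1$, $0<\rho<1$, and suppose that
\begin{equation}\label{hyp}
\omega(s)\leq Ms^\alpha\qquad\text{for all }s\geq r .
\end{equation}
Then, with $\delta=C_0^2r/\rho$,
$$\omega(r)\leq C_1\omega(\rho)^{1/2}r^\alpha+C_1\sup_{\sigma,\tau}\int I_\sigma(\theta,\delta)\,d\tau(\theta).$$
The supremum is over the measures $\sigma$ on $B_2^2$ and $\tau$ on $\Sp^1$, of mass at most $1$, such that:
\begin{itemize}
\item[(a)] for $s\geq r$, strips of width $s$ have $\sigma$-measure at most $C_1(s/\rho)^\alpha$, and discs of radius $s$ have $\sigma$-measure at most $C_1^2(s/\rho)^{2\alpha}$;
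\item[(b)] $\tau\{\theta:|\ip\theta e|\leq s\}\leq C_1\omega(s/\rho^d)$ for all $e\in\Sp^1$ and $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The constants in this proof may depend on $M$, but not on $r,\alpha,\rho$. By symmetry, it is enough to estimate $\mu\{x:|\ip xw|\leq r\}$ for a unit vector $w$. Two applications of Lemma \ref{pivot} with $k=1$ bound this number by the $\nu^{d-3}\times\nu\times\mu^{d-3}\times\mu\times\mu$-measure of the set of $(G,u,F,x,x')$ such that
\begin{equation}\label{event}
\dist(x',\lin(z,F,x))\leq C_0^2r .
\end{equation}
Here $F$ and $G$ are $(d-3)$-tuples, and $z$ is a unit normal of $\lin(w,G,u)$, which is almost always a hyperplane. Fix $G$ for which $E=\lin(w,G)^\perp$ is a plane. Then $z=z(u)$ spans $E\cap u^\perp$.

For fixed $u,F,x$, the points $x'$ satisfying (\ref{event}) have measure at most $Cr^\alpha$. So, with an error of at most $C\omega(\rho)r^\alpha$, we may restrict ourselves to those $F=(f_1,\dots,f_{d-3})$ for which
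$$\dist(f_i,E+\lin(f_1,\dots,f_{i-1}))>\rho\qquad\text{for all }i .$$
Fix such an $F$, and denote by $\bar v$ the projection of a vector $v$ onto the three-dimensional space $F^\perp$. Then
\begin{equation}\label{transversal}
|\bar v|\geq[v,F]\geq\rho^d|v|,\qquad v\in E .
\end{equation}
Hence $\bar E$ is a plane. Let $n$ be its unit normal in $F^\perp$, and let $Z=\{x:|\ip xn|\leq\rho\}$. The triples $(u,x,x')$ with $x\in Z$ again contribute at most $C\omega(\rho)r^\alpha$.

Next consider the triples with $x'\in Z$. Fix $u$, and let $D(x')=\max\{r,\dist(x',\lin(z,F))\}$. Computing $[z,F,x,x']$ in two ways, we see that (\ref{event}) implies
$$\dist(x',\lin(z,F))\,\dist(x,\lin(z,F,x'))\leq C_0^2r .$$
So, for fixed $x'$, the admissible points $x$ have measure at most $C(r/D(x'))^\alpha$. By (\ref{hyp}) and Lemma \ref{pivot} with $k=2$, we have $\mu\{D^{-\alpha}>t\}\leq Ct^{-2}$ for all $t>0$. The contribution of these triples is therefore at most
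$$Cr^\alpha\int_0^\infty\min\{\omega(\rho),Ct^{-2}\}\,dt\leq C\omega(\rho)^{1/2}r^\alpha .$$

It remains to treat $x,x'\notin Z$. The map $\Psi(x)=\rho\big(\bar x/\ip xn-n\big)$ takes $\Sp^{d-1}\setminus Z$ into the unit disc of $\bar E$. Let $\theta(u)\in\bar E$ be a unit vector orthogonal to $\bar z$. Define $\sigma$ and $\tau$ as the images of $\mu|_{\Sp^{d-1}\setminus Z}$ under $\Psi$ and of $\nu$ under $\theta$, both divided by $\omega(1)$. By (\ref{event}),
$$|\ip x\theta\ip{x'}n-\ip{x'}\theta\ip xn|=[\bar z/|\bar z|,\bar x,\bar x']\leq C_0^2r ,$$
and so $|\ip{\Psi(x)-\Psi(x')}\theta|\leq\delta$. Thus the remaining triples have measure at most $C\int I_\sigma(\theta,\delta)\,d\tau$.

Let us check (a) and (b). The preimage under $\Psi$ of a strip of width $s$ lies within $s/\rho$ of a hyperplane. The preimage of the disc with center $a$ and radius $s$ lies within $s/\rho$ of $\lin(F,n+a/\rho)$, which has codimension $2$. So (a) follows from (\ref{hyp}) and Lemma \ref{pivot}. For (b), let $e,e'$ be an orthonormal basis of $\bar E$, and let $v$ be the projection of $e'$ onto $E$. By (\ref{transversal}), $|v|\geq\rho^d$. If $v'\in E$ is a unit vector orthogonal to $v$, then
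$$|\ip\theta e|=\frac{|\ip{\bar z}{e'}|}{|\bar z|}\geq|\ip zv|\geq\rho^d|\ip z{\hat v}|\geq\rho^d|\ip u{v'}| ,$$
where the last step uses that $z$ is orthogonal to the projection of $u$ onto $E$. This gives (b).
\end{proof}

We need two estimates for $I_\sigma$. Both start from the following observation. Suppose that $\|\sigma\|\leq1$ and that strips of width $\delta$ have measure at most $b$. Then $I_\sigma\leq2b$. Partition the plane into half-open strips $T$ of width $\delta$, orthogonal to $\theta$, so that $I_\sigma(\theta,\delta)\leq3\sum_T\sigma(T)^2$. Given $\kappa>0$, call $T$ {\em heavy} if $\sigma(T)\geq\kappa b$. There are at most $1/(\kappa b)$ heavy strips, and the other strips contribute at most $\kappa b$ to $\sum\sigma(T)^2$. Hence
\begin{equation}\label{heavy}
\text{if $I_\sigma(\theta,\delta)\geq6\kappa b$, then the union of the heavy strips has measure at least $\kappa$.}
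\end{equation}

The first estimate requires no power bound for $\sigma$. Its proof adapts the cell decomposition proof of the Szemer\'edi--Trotter theorem (see \cite{ST,CEGSW}).

\begin{lemma}\label{cells}
For every $0<\kappa<1$ there are $J\in\mathbb N$ and $b_0>0$ with the following property. Let $\|\sigma\|\leq1$, $\delta,\eta>0$ and $0<b\leq b_0$. Suppose that strips of width $\delta$ have measure at most $b$ and that discs of radius $2\delta/\eta$ have measure at most $b^2$. If $\theta_1,\dots,\theta_J\in\Sp^1$ and $[\theta_i,\theta_j]\geq\eta$ for $i\neq j$, then $I_\sigma(\theta_j,\delta)<6\kappa b$ for some $j$.
\end{lemma}

\begin{proof}
Take an integer $\ell\geq288\kappa^{-8}$, and put $J=\ell^2+1$, $b_0=1/(\kappa\ell)$ and $N=1/(\kappa b)\geq\ell$. Assume that the conclusion fails, and let $H_j$ be the union of the heavy strips for $\theta_j$. By (\ref{heavy}) and H\"older's inequality, $\int(\sum_j1_{H_j})^3d\sigma\geq\kappa^3J^3$. So there are $i\neq k$ such that the restriction $\sigma'$ of $\sigma$ to $H_i\cap H_k$ satisfies $\sum_j\sigma'(H_j)\geq\kappa^3J-1\geq\kappa^3J/2$. Hence
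\begin{equation}\label{many}
\sum_j\sigma'(H_j)^2\geq\kappa^6J/4 .
\end{equation}
Note that two points which share a strip for two different directions are at distance at most $2\delta/\eta$.

Group consecutive strips for $\theta_i$ into at most $2N/\ell$ slabs, each containing at most $\ell$ heavy strips, and do the same for $\theta_k$. The two families of slabs divide the plane into cells. Each cell has $\sigma'$-measure at most $\ell^2b^2$, because the intersection of two non-parallel strips has measure at most $b^2$. A line meets at most $4N/\ell$ cells. Since every slab has width at least $\delta$, a strip of width $\delta$ meets only the cells met by its middle line and their neighbors, that is, at most $36N/\ell$ cells.

Thus the heavy strips for $\theta_j$ and the cells cut $H_j$ into at most $36N^2/\ell$ pieces. Let $W_j$ be the set of pairs of points which lie in the same piece. By the Cauchy--Schwarz inequality and (\ref{many}),
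$$\sum_j(\sigma'\times\sigma')(W_j)\geq\frac\ell{36N^2}\cdot\frac{\kappa^6J}4=\frac{\ell\kappa^8}{144}Jb^2\geq2Jb^2 .$$
The pairs at distance at most $2\delta/\eta$ contribute at most $Jb^2$ to this sum. Any other pair belongs to at most one $W_j$, and then its two points lie in the same cell. Such pairs contribute at most $\ell^2b^2$. So $J\leq\ell^2$, a contradiction.
\end{proof}

\begin{lemma}\label{holder}
There are $M,\alpha>0$ such that $\omega(r)\leq Mr^\alpha$ for all $r>0$.
\end{lemma}

\begin{proof}
Let $M=2\omega(1)$, and let $C_1$ be given by Lemma \ref{reduction}. Choose first $\rho$ and $\kappa$, which determines $J$ and $b_0$, and then $\eta$, all in $(0,1)$, so that
\begin{equation}\label{choice}
C_1\omega(\rho)^{1/2}+12C_1^2\kappa+4C_1^3J\omega(\eta/\rho^d)\leq M/2 .
\end{equation}
Next choose $r_0\in(0,1)$ with $\omega(r_0)\leq Mb_0/(4C_1)$. Finally, take $\alpha\in(0,1]$ so small that $r_0^\alpha\geq1/2$ and $(2C_0^2/(\rho^2\eta))^\alpha\leq2$. Then (\ref{hyp}) holds for $r=r_0$.

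Suppose that (\ref{hyp}) holds for some $r\leq r_0$. We claim that $\omega(r)\leq Mr^\alpha/2$. This gives (\ref{hyp}) for $r/2$, and the lemma follows by induction. Put $b=2C_1r^\alpha$. If $b>b_0$, the claim follows from the choice of $r_0$. If $b\leq b_0$, then Lemma \ref{cells} applies to every $\sigma$ in Lemma \ref{reduction}. Taking a maximal separated family among the directions with $I_\sigma(\theta,\delta)\geq6\kappa b$, we cover these directions by fewer than $J$ sets $\{\theta:[\theta,\theta_j]<\eta\}$. By (b),
$$\int I_\sigma(\theta,\delta)\,d\tau(\theta)\leq6\kappa b+2bJC_1\omega(\eta/\rho^d),$$
and the claim follows from Lemma \ref{reduction} and (\ref{choice}).
\end{proof}

To increase the exponent we use the discretized projection theorem of Bourgain \cite{Bo}. The formulation below is the planar case of \cite[Theorem 1]{He}.

\begin{oldtheorem}\label{bourgain}
For every $0<\alpha<1$ there is $\eps_0>0$ such that the following holds for all small $\delta>0$. Let $A\subset2B_2^2$ be a $\delta$-separated set with $\#A\geq\delta^{-2\alpha+\eps_0}$, and let $\tau$ be a probability measure on $\Sp^1$. Suppose that, for all $s\geq\delta$, $a\in\R^2$ and $e\in\Sp^1$,
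$$\#\big(A\cap(a+sB_2^2)\big)\leq\delta^{-\eps_0}s^\alpha\,\#A,\qquad\tau\{\theta:|\ip\theta e|\leq s\}\leq\delta^{-\eps_0}s^\alpha .$$
Then, for all $\theta$ outside a set of $\tau$-measure at most $\delta^{\eps_0}$ and all $A'\subset A$ with $\#A'\geq\delta^{\eps_0}\#A$, at least $\delta^{-\alpha-\eps_0}$ intervals of length $\delta$ are needed to cover $\{\ip a\theta:a\in A'\}$.
\end{oldtheorem}

\begin{lemma}\label{gain}
For every $0<\alpha<1$ there is $\eps>0$ such that the following holds for all small $\delta>0$. Let $\sigma$ and $\tau$ be measures on $B_2^2$ and $\Sp^1$ of mass at most $1$. Suppose that, for $s\geq\delta$, strips of width $s$ have $\sigma$-measure at most $\delta^{-\eps}s^\alpha$, discs of radius $s$ have $\sigma$-measure at most $\delta^{-\eps}s^{2\alpha}$, and $\tau\{\theta:|\ip\theta e|\leq s\}\leq\delta^{-\eps}s^\alpha$ for all $e\in\Sp^1$. Then
$$\int I_\sigma(\theta,\delta)\,d\tau(\theta)\leq\delta^{\alpha+\eps}.$$
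\end{lemma}

\begin{proof}
Let $\eps=\min\{\eps_0,1\}/5$, and assume that the conclusion fails. Put $b=\delta^{\alpha-\eps}$ and $\kappa=\delta^{2\eps}/12$. Since $I_\sigma\leq2b$, the set $\Theta$ of directions with $I_\sigma(\theta,\delta)\geq\delta^{\alpha+\eps}/2=6\kappa b$ has $\tau(\Theta)\geq\delta^{2\eps}/4$. By (\ref{heavy}), for each $\theta\in\Theta$ the heavy strips, at most $12\delta^{-\alpha-\eps}$ in number, have total measure at least $\kappa$.

Partition the plane by a square grid of side $\delta$. The squares of measure at most $\delta^3$ have total measure $O(\delta)$. Divide the others into $O(\log(1/\delta))$ classes, in each of which the measures lie in an interval $(t,2t]$. By the pigeonhole principle, there are a class and a set $\Theta'\subset\Theta$ with $\tau(\Theta')\geq\delta^{3\eps}$ such that, for each $\theta\in\Theta'$, the squares of this class which meet a heavy strip have total measure at least $\delta^{3\eps}$.

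Let $A_\theta$ be the set of centers of these squares, and $A$ the set of centers of all squares of the class. Then $\delta^{3\eps}/2\leq t\,\#A_\theta\leq t\,\#A\leq1$. Hence $\#A_\theta\geq\frac12\delta^{3\eps}\#A$, and for $s\geq\delta$,
$$\#\big(A\cap(a+sB_2^2)\big)\leq t^{-1}\sigma(a+2sB_2^2)\leq8\delta^{-4\eps}s^{2\alpha}\,\#A .$$
Taking $s=\delta$ and $a\in A$, we also get $\#A\geq\delta^{-2\alpha+4\eps}/8$. So, for small $\delta$, Theorem \ref{bourgain} applies to $A$ and to the normalized restriction of $\tau$ to $\Theta'$. But for every $\theta\in\Theta'$ the projection of $A_\theta$ is covered by $O(\delta^{-\alpha-\eps})$ intervals of length $\delta$, a contradiction.
\end{proof}

\begin{lemma}\label{caps}
For every $\gamma>0$ there is $C_\gamma$ such that every spherical cap of radius $r\leq1$ has $\mu$-measure and $\nu$-measure at most $C_\gamma r^{d-1-\gamma}$.
\end{lemma}

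\begin{proof}
Let $\alpha_0$ be the supremum of those $\alpha\leq1$ for which $\omega(r)=O(r^\alpha)$. By Lemma \ref{pivot} with $k=d-1$, it suffices to show that $\alpha_0=1$. Lemma \ref{holder} gives $\alpha_0>0$. Suppose that $\alpha_0<1$, and let $\eps$ correspond to $\alpha_0$ in Lemma \ref{gain}.

For a small fixed $t>0$, apply Lemma \ref{reduction} with $\alpha=\alpha_0-t^2$ and $\rho=r^t$, so that $\delta=C_0^2r^{1-t}$. For $s\geq\delta$ we have
$$(s/\rho)^\alpha\leq(s/\rho^d)^\alpha\leq r^{-dt}\delta^{-t^2}s^{\alpha_0}.$$
Thus, if $t$ is small enough, (a) and (b) imply the assumptions of Lemma \ref{gain}, with exponent $\alpha_0$, for all small $r$. We obtain
$$\omega(r)=O\big(r^{(\alpha_0-t^2)(1+t/2)}+r^{(1-t)(\alpha_0+\eps)}\big).$$
For small $t$ both exponents exceed $\alpha_0$, which contradicts the definition of $\alpha_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

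We first dispose of direct sums. By affine invariance, we may take them to be orthogonal. Since
$$\Pi(K_1\times K_2)=\big(|K_2|\,\Pi K_1\big)\times\big(|K_1|\,\Pi K_2\big),$$
we have $P(K_1\times K_2)=P(K_1)P(K_2)$ and $P(\Pi(K_1\times K_2))=P(\Pi K_1)P(\Pi K_2)$. By (\ref{schneider}) and its equality case, a direct sum is a fixed point if and only if all its summands are. Every segment is a fixed point, and a planar body is a fixed point exactly when it is centrally symmetric. So it remains to show that an indecomposable fixed point $K$ in $\R^d$, $d\geq3$, is of type (iii). Let $\mu,\nu$ be as in (\ref{system}).

\medskip
\noindent{\em Smoothness.} Lemma \ref{caps} allows us to start a polynomial approximation argument in the spirit of \cite{FNRZ,SZ}. Let $\RR$ be the spherical Radon transform. It multiplies the spherical harmonics of degree $k$ by a factor which is $O(k^{-(d-2)/2})$, and hence $O(k^{-1/2})$ (see \cite[Lemma 3.4.7]{Gr}).

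Formula (\ref{defQ}) makes sense for signed measures, and $\Q$ preserves weak$^*$ convergence of bounded sequences. If a measure has a continuous even density $\varphi$, then, by the Blaschke--Petkantschin formula (see also \cite{W2}), its image has the density
\begin{equation}\label{density}
\Q\varphi(u)=c_d\int_{(\Sp^{d-1}\cap u^\perp)^{d-1}}\det(x_1,\dots,x_{d-1},u)^2\,\varphi(x_1)\cdots\varphi(x_{d-1})\,dx_1\dots dx_{d-1},
\end{equation}
with $c_d>0$. As observed in \cite{SZ}, expanding the determinant shows that $\Q\varphi$ is a fixed linear combination of products
\begin{equation}\label{products}
p_0\,\RR(p_1\varphi)\cdots\RR(p_{d-1}\varphi),
\end{equation}
where the $p_i$ are quadratic monomials.

Denote by $H_k^\mu$ the $k$-th spherical harmonic of $\mu$. Fix a smooth function $\eta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\mu_j=\sum_k\eta(2^{-j}k)H_k^\mu$. For every $l$, the kernel of this summation method is $O\big(2^{j(d-1)}(1+2^j|x-y|)^{-l}\big)$; see \cite[Section 2.6]{DX}. Hence the polynomials $\mu_j$ are bounded in $L^1$ and converge weak$^*$ to $\mu$. Summing over dyadic caps and using Lemma \ref{caps} with $\gamma=1/(6d)$, we also get
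\begin{equation}\label{sup}
\|\mu_j\|_\infty\leq C2^{\gamma j}.
\end{equation}

Say that $\mu$ has {\em order} $s$ if $\|\sum_{2^j\leq k<2^{j+1}}H_k^\mu\|_2=O(2^{-sj})$. By (\ref{sup}), $\mu$ has order $-\gamma$. Suppose that it has order $s\geq-\gamma$. Then $\|\mu_{j+1}-\mu_j\|_2=O(2^{-sj})$, and $p_i(\mu_{j+1}-\mu_j)$ has no harmonics of degree less than $2^j-2$. So
$$\|\RR(p_i(\mu_{j+1}-\mu_j))\|_2=O\big(2^{-(s+1/2)j}\big).$$
Changing the factors in (\ref{products}) one at a time, and estimating the others by (\ref{sup}), we find that
$$\|\Q\mu_{j+1}-\Q\mu_j\|_2=O\big(2^{(d-2)\gamma j}\,2^{-(s+1/2)j}\big)=O\big(2^{-(s+1/3)j}\big).$$
Therefore $\Q\mu_j$ converges in $L^2$. Its limit must be the density of $\Q\mu=\nu$, and its distance from the limit is $O(2^{-(s+1/3)j})$. By (\ref{products}), $\Q\mu_j$ is a polynomial of degree $O(2^j)$. It follows that $\nu$ has order $s+1/3$. Interchanging $\mu$ and $\nu$ and repeating, we see that both measures have all orders. Thus $\mu$ and $\nu$ have nonnegative $C^\infty$ densities $f$ and $g$.

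\medskip
\noindent{\em Positivity.} If $f(x)>0$, then (\ref{density}) shows that $g>0$ on $\Sp^{d-1}\cap x^\perp$. The same holds with $f$ and $g$ interchanged. Since $d\geq3$, any two vectors have a common orthogonal unit vector. Hence $f$ is positive everywhere, and so is $g$.

\medskip
\noindent{\em Analyticity.} Fix $s>(d-1)/2$, so that the Sobolev space $W^s$ of even functions with $s$ derivatives in $L^2(\Sp^{d-1})$ is an algebra of continuous functions. By (\ref{products}), $\Q^2$ is a continuous polynomial map from $W^s$ to $W^{s+1}$. Let $\pi_N$ be the projection onto the harmonics of degree at most $N$, and consider the equation
$$w=(I-\pi_N)\Q^2(v+w),\qquad v\in\pi_NW^s,\quad w\in(I-\pi_N)W^s .$$
It is satisfied by $v=\pi_Nf$, $w=f-\pi_Nf$. At this point, the derivative of the right-hand side with respect to $w$ has norm $O(1/N)$ on $W^s$. Fix a large $N$. By the analytic implicit function theorem in Banach spaces, all nearby solutions have the form $w=\Gamma(v)$, where $\Gamma$ is real analytic.

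For $U\in SO(d)$, the function $f\circ U$ is also fixed by $\Q^2$. So, for $U$ near the identity,
$$f\circ U=(\pi_Nf)\circ U+\Gamma\big((\pi_Nf)\circ U\big).$$
The polynomial $(\pi_Nf)\circ U$ depends analytically on $U$. Hence $U\mapsto f\circ U\in W^s$ is real analytic near the identity. For each unit vector $u$, the same is then true of
$$h_K(Uu)=\frac12\int_{\Sp^{d-1}}|\ip xu|\,f(Ux)\,dx .$$
Thus $h_K$ is real analytic on the sphere. The product of the principal radii of curvature of $K$ is the density $2g$ of $S_K$, which is positive. So $\nabla h_K$ is a real analytic diffeomorphism of $\Sp^{d-1}$ onto the boundary of $K$, and the Gauss curvature is positive (see \cite[Section 2.5]{Sc2}). This completes the proof. \hfill$\Box$

\bigskip

We close with a comment on the remaining problem. The estimates of Section 3 concern small scales, and they give no information on the distance of a body of type (iii) from the ball. In particular, they do not place it in the neighborhoods covered by \cite{SZ} and \cite{Iv}. We expect that these bodies are ellipsoids, and hence that every fixed point is a direct sum of segments, centrally symmetric planar bodies and ellipsoids.

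\end{document}
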